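# Hyperbolization of open 3-manifolds of bounded genus

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine which open 3-manifolds with an exhaustion of bounded genus carry a complete hyperbolic metric. No incompressibility is assumed and the space of ends is arbitrary. As an application, a hyperbolic 3-manifold that is an increasing union of handlebodies of bounded genus is an open handlebody.

## Introduction

Agol asked for a characterization of the hyperbolic 3-manifolds with infinitely generated fundamental group [DHM, 5.1]. Cremaschi showed that local hyperbolicity and the absence of divisible elements are not enough, even up to homotopy equivalence [C1, C2]. After earlier constructions in [SS, BMNS], he solved the problem in the class $\mathcal M^B$ of manifolds exhausted by compact hyperbolizable submanifolds whose boundary components are incompressible and of bounded genus [C3].

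We keep only the bound on the genus. An open 3-manifold has *bounded genus* if it is exhausted by compact submanifolds whose boundary components have uniformly bounded genus. This class contains $\mathcal M^B$, all tame manifolds, the Whitehead manifold and every increasing union of genus $g$ handlebodies. The answer uses pared manifolds that need not be compact, see Definitions 1.1 and 1.2.

**Theorem 1.** *Let $M$ be an open orientable 3-manifold of bounded genus with non-abelian fundamental group. Then $M$ admits a complete hyperbolic metric if and only if it is the interior of a pared manifold $(X,P)$ such that:*

*(a) $X$ is exhausted by compact submanifolds whose frontier components are essential surfaces of uniformly bounded Euler characteristic;*

*(b) a closed curve that can be homotoped off every compact subset of $X$ is null-homotopic or homotopic into $P$.*

In the abelian case the hyperbolic manifolds are $\mathbb R^3$, $S^1\times\mathbb R^2$ and $T^2\times\mathbb R$. For compact $X$ both conditions are empty, so Theorem 1 extends the description of the finitely generated case given by Thurston's theorem and the Tameness Theorem [Ag, CG]. Its main content is that hyperbolicity forces incompressibility away from the tame part of the manifold. This has the following consequences.

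**Theorem 2.** *Let $M$ be an open orientable hyperbolic 3-manifold of bounded genus.*

1. *If $\pi_1(M)$ is non-abelian and freely indecomposable, then $M\in\mathcal M^B$.*
2. *If $\pi_1(M)$ contains no closed surface group of positive genus, then $M$ is an open handlebody. This applies to increasing unions of handlebodies of bounded genus.*

Thus, for bounded genus and freely indecomposable groups, the standing hypotheses of [C3] are necessary for hyperbolicity. Part (2) is a tameness statement that does not assume finite generation. We do not treat manifolds of unbounded genus.

To prove necessity we remove from $M$ the image of a large convex polytope whose vertices lie in the orbit of one of its interior points. What remains is locally CAT($-1$), and in it a distant compressible surface can be pulled back to a fixed compact set. This is a variant of shrinkwrapping [CG, So], close to the polyhedral versions of Choi and Bowditch [Ch, Bow]. For sufficiency we take a limit of representations as in [SS, C3], and identify the geometric limit by a degree argument. The proof of Theorem 2 is related to the tubing argument of [FF].

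**Notation:** Manifolds and surfaces are orientable, and hyperbolic manifolds are connected and complete. We write $\operatorname{Fr}Y$ for the frontier of $Y$. A *lift* of a subset is a component of its preimage in the universal cover. A closed curve on a surface is *non-peripheral* if it is homotopic neither to a point nor into the boundary.

## 1. Background

**Definition 1.1.** A *pared manifold* $(X,P)$ consists of a connected irreducible 3-manifold $X$ with non-abelian fundamental group and a subsurface $P\subset\partial X$, closed as a subset, such that:

(i) the components of $P$ are $\pi_1$-injective tori or annuli $S^1\times J$, where $J\subset\mathbb R$ is a closed, possibly unbounded, interval;

(ii) the closures of the components of $\partial X\setminus P$, called *free sides*, are compact and have negative Euler characteristic;

(iii) a non-trivial element of $\pi_1(X)$ preserves at most one lift of $P$;

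(iv) every $\mathbb Z^2\leq\pi_1(X)$ is conjugate into the group of a component of $P$.

Condition (iii) says that every $\pi_1$-injective annulus with boundary in $P$ is homotopic rel boundary into $P$. A homotopically non-trivial closed curve is *parabolic* if it is homotopic into $P$, and *loxodromic* otherwise.

**Definition 1.2.** A *block* is a compact codimension zero submanifold of $X$ whose frontier is a properly embedded surface, with boundary a union of non-contractible curves in $\operatorname{int}P$. A block is *large* if it is connected and its fundamental group has non-abelian image in $\pi_1(X)$.

Throughout, $V$ denotes $X$ or the closure of a component of the complement of a large block $K$. A compact connected properly embedded surface $(F,\partial F)\subset(V,\operatorname{int}P)$ is *essential in $V$* if $\chi(F)<0$, it is $\pi_1$-injective in $V$, and no non-peripheral curve of $F$ is homotopic in $V$ into $P$. We say *essential* when $V=X$, and *essential outside $K$* otherwise.

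### 1.1. Compact manifolds

We use the following standard consequences of [Wa].

**(W1)** A compact connected properly embedded surface with $\chi\geq0$, whose boundary curves are non-contractible in $P$, cuts off a compact submanifold whose group has abelian image in $\pi_1(X)$. This submanifold cannot contain a large block. Hence $V$ is irreducible and, by the Annulus Theorem, $(V,P\cap V)$ satisfies (iii).

**(W2)** Disjoint homotopic essential surfaces in $V$ cobound a product $F\times I$ with $\partial F\times I\subset P$. Two finite systems of disjoint essential surfaces that are componentwise homotopic are isotopic as sets.

**(W3)** Let $Y$ be a connected block with essential frontier that is not an $I$-bundle with $\partial I$-bundle $\operatorname{Fr}Y$. An embedding of $(Y,P\cap Y)$ as a block that is homotopic to the inclusion is ambient isotopic to it.

Let $W$ be compact and irreducible, and let $T\subset\partial W$ be a compact $\pi_1$-injective surface. The *characteristic submanifold* of $(W,T)$ consists of $I$-bundles meeting $T$ in their $\partial I$-bundles and Seifert manifolds meeting $T$ in unions of fibres. Every $\pi_1$-injective map of an annulus to $(W,T)$ is homotopic, as a map of pairs, into $T$ or into this submanifold [JS, Jo].

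**Theorem 1.3** (Thurston). *Let $(W,Q)$ be a compact pared manifold with $\partial W\neq\varnothing$.*

1. *The complement in $W$ of the free sides is the non-cuspidal part of a geometrically finite hyperbolic manifold. The convex core is homeomorphic to $W\setminus Q$, unless $W$ is an $I$-bundle whose $\partial I$-bundle is the union of the free sides.*
2. *Suppose the free sides are $\pi_1$-injective. There is an $I$-bundle in $W$, the window, with $\partial I$-bundle in the free sides and frontier a union of $\pi_1$-injective annuli, with the following property. The discrete faithful representations of $\pi_1(W)$ in $\mathrm{PSL}_2(\mathbb C)$ that are parabolic on $Q$ are bounded up to conjugacy on the group of each component of its complement.*

For (1) see [Ka]. Part (2) is the first assertion of [Th2, Theorem 0.1], see also [MS]. We do not use the second assertion of that theorem, which is corrected in [Oh].

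**Lemma 1.4.** *Suppose $P=\partial X$. Let $G$ be a finite union of disjoint essential surfaces, and let $g:(G,\partial G)\to(X,P)$ be homotopic to the inclusion. Then $G$ is ambient isotopic into any neighbourhood of $g(G)$.*

*Proof.* This is the usual application of [FHS, §§5–7], see also [JR]. Choose a metric that is so large away from $g(G)$ that least area representatives of the components lie in the given neighbourhood. Each is embedded or double covers a one-sided surface, and their images are disjoint or equal. A small perturbation makes them embedded and disjoint. Now apply (W2). ∎

### 1.2. Essential exhaustions

**Lemma 1.5.** *If $Y$ is a connected block with essential frontier, then $(Y,P\cap Y)$ is pared, and every parabolic curve in $Y$ is homotopic in $Y$ into $P$.*

*Proof.* In the universal cover of a surface with $\chi<0$, distinct boundary lines have non-commuting stabilizers. Lifts of $P$ have abelian stabilizers. So, for $\pi_1$-injective surfaces with $\chi<0$,

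$$\text{a lift of the surface meets a lift of }P\text{ in at most one line.}\tag{1}$$

It follows that a lift $\tilde P$ meets a lift $\tilde Y$ in a connected set. Suppose $\gamma\neq1$ preserves both, and they are disjoint. Then $\gamma$ preserves the lift $\tilde F\subset\operatorname{Fr}\tilde Y$ separating them. Since $F$ is essential, $\gamma$ preserves a boundary line of $\tilde F$, and hence a second lift of $P$. This contradicts (iii). Thus $\gamma$ preserves the lift $\tilde P\cap\tilde Y$ of $P\cap Y$, and the lemma follows. ∎

**Remark 1.6.** In a compact surface, a chain of pairwise non-isotopic $\pi_1$-injective subsurfaces without disk or annulus components has length bounded in terms of $\chi$. Indeed, each step down either decreases $|\chi|$, or preserves it and increases the number of boundary curves.

**Lemma 1.7.** *Let $\{X_n\}$ exhaust $X$ by connected blocks with essential frontier, and fix $k$. Suppose that for every $n$ some loxodromic curve in $X_k$ can be homotoped off $X_n$. Then there is a connected $\pi_1$-injective subsurface $R\subset\operatorname{Fr}X_k$ that contains a loxodromic curve and is homotopic to a subsurface of $\operatorname{Fr}X_n$ for every $n>k$.*

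*Proof.* Let $W_n=\overline{X_n\setminus X_k}$. Take the components of the characteristic submanifold of $(W_n,\operatorname{Fr}W_n)$ that meet both $\operatorname{Fr}X_k$ and $\operatorname{Fr}X_n$, and let $\Phi_n$ be their intersection with $\operatorname{Fr}X_k$. These components are products or Seifert manifolds, so each component of $\Phi_n$ is homotopic to a subsurface of $\operatorname{Fr}X_n$.

A non-trivial curve on $\operatorname{Fr}X_k$ is homotopic in $W_n$ into $\operatorname{Fr}X_n$ exactly when it is homotopic in $\operatorname{Fr}X_k$ into $\Phi_n$. Cutting the given homotopies along the frontiers shows that $\Phi_n$ contains a loxodromic curve. In the same way every curve of $\Phi_{n+1}$ is homotopic into $\Phi_n$, so each component of $\Phi_{n+1}$ is isotopic into $\Phi_n$. König's lemma gives components $R_n\subset\Phi_n$, nested up to isotopy, that contain loxodromic curves. They stabilize by Remark 1.6. ∎

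So if $X$ is non-compact and satisfies (a) and (b), we can pass to a subsequence of the exhaustion for which

$$\text{no loxodromic curve in }X_n\text{ is homotopic into }\overline{X\setminus X_{n+1}}.\tag{2}$$

## 2. Construction of the Exhaustion

### 2.1. Tightening

Let $K$ be a large block in the interior of a block $Y$. We *tighten $Y$ outside $K$* by repeating the following moves for as long as possible.

1. Compress $\operatorname{Fr}Y$ along a compressing disk in $X\setminus K$.
2. Compress $\operatorname{Fr}Y$ along an embedded annulus in $X\setminus K$ that joins a non-peripheral curve of $\operatorname{Fr}Y$ to a non-contractible curve of $P$, and otherwise misses $\operatorname{Fr}Y$.
3. If a component of $\operatorname{Fr}Y$ has $\chi\geq0$, delete it by adding or removing the submanifold given by (W1).

Put $\xi=3g+b$ for a surface of genus $g$ with $b$ boundary curves. Each of the first two moves replaces a component by at most two *descendants* with smaller $\xi$, so the process stops. The resulting block still contains $K$ in its interior.

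**Lemma 2.1.** *After tightening, every component of $G=\operatorname{Fr}Y$ is essential outside $K$.*

*Proof.* The components have $\chi<0$, and by the Loop Theorem each is $\pi_1$-injective in the $V$ that contains it. Suppose that, in the universal cover of $V$, an element $\gamma$ is non-peripheral in a lift $\tilde G$ and preserves a lift $\tilde P$. These lifts are disjoint, since otherwise $\gamma$ would commute with a peripheral element.

Replace $\tilde G$ by the last lift of $G$ that separates it from $\tilde P$, if there is one. This lift is $\gamma$-invariant, and $\gamma$ is non-peripheral in it by (iii). Using (1), we get a singular annulus in $V$ cut along $G$, from a non-peripheral curve to $P$.

Enclose this annulus in a compact irreducible submanifold, and homotope it into the characteristic submanifold relative to $G$ and a slightly shrunken copy of $P$. The component containing it meets $P$, so is fibred by circles. An embedded vertical annulus in that component allows move 2, a contradiction. ∎

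Now let $\{K_j\}$ exhaust $X$ by large blocks. Let $Y_m$ be blocks containing $K_m$ in their interiors, with $\xi$ uniformly bounded on the frontier components. Tighten $Y_m$ outside $K_m$, then outside $K_{m-1}$, and so on. Call the results $Y_m^m,Y_m^{m-1},\dots,Y_m^1$. A *line of descent* is a choice of components $T_m^j\subset\operatorname{Fr}Y_m^j$, each equal to or descended from $T_m^{j+1}$.

**Lemma 2.2.** *Given lines of descent for infinitely many $m$, there are $j_0$ and a subsequence along which $T_m^{j_0}$ leaves every compact set.*

*Proof.* Pass to a diagonal subsequence on which, for each $j$, the number $\xi(T_m^j)$ is eventually a constant $\xi_j$. The $\xi_j$ are non-decreasing and bounded, so they are constant for $j\geq j_0$. For each such $j$ and all large $m$ we then have $T_m^{j_0}=T_m^j$, and this surface misses $K_j$. ∎

### 2.2. A negatively curved complement

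Let $N=\mathbb H^3/\Gamma$ be a hyperbolic manifold whose convex core has non-empty interior.

**Lemma 2.3.** *Every compact subset of the interior of the convex core lies in a relatively compact open set $\Delta$ such that $N\setminus\Delta$ is a polyhedron whose length metric is locally CAT($-1$).*

*Proof.* Let $x_0$ be an interior point of the convex hull of the limit set. The orbit $\Gamma x_0$ accumulates on the whole limit set. So the convex hull $Q$ of a large finite subset of $\Gamma x_0$ contains $x_0$ in its interior, and the image $\Delta$ of $\operatorname{int}Q$ contains the given compact set.

All vertices of $Q$ project into $\Delta$. Hence the link $L$ of a point of $N\setminus\Delta$ is the complement in $S^2$ of finitely many open lunes, hemispheres being allowed. By the link condition [BH, II.5.2] it is enough to show that $L$ is CAT(1).

The links in $L$ are subcomplexes of a circle of length $2\pi$, so $L$ is locally CAT(1). If it is not CAT(1), it contains a simple closed geodesic $c$ of length less than $2\pi$ [BH, II.4.16]. As a polygon in $S^2$, the curve $c$ lies in an open hemisphere and bounds a compact disk $D$ there.

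Each lune is connected, misses $c$, and has antipodal points in its closure. So it misses $D$, and $D\subset L$. But $D$ has a corner of angle less than $\pi$, at which $c$ can be shortened. This is a contradiction. ∎

Let $Z$ be $N$ or one of the finitely many components of $N\setminus\Delta$. A non-trivial closed curve in $Z$ is *cuspidal* if it can be homotoped in $Z$ arbitrarily far into a cusp of $N$.

Every non-trivial curve is cuspidal or homotopic to a closed geodesic of $Z$. To see this, take a length minimizing sequence of representatives. If no subsequence converges, the sequence leaves every compact set. The curve is then non-trivial in $N$, since otherwise a representative would contract far from $\Delta$. It is not loxodromic in $N$ either. So it is parabolic, its representatives stay at bounded distance from a fixed cusp neighbourhood disjoint from $\Delta$, and a distant one can be pushed into the cusp without meeting $\Delta$.

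**Lemma 2.4.** *Let $S$ be a compact connected surface with $\chi(S)<0$, and let $f:S\to Z$ be $\pi_1$-injective with cuspidal boundary curves. Let $\alpha\subset S$ be a non-peripheral simple curve whose image is homotopic to a closed geodesic $\alpha^*$. Then, for some complete finite area hyperbolic metric on $\operatorname{int}S$, the map $f$ is homotopic to a 1-Lipschitz map whose image contains $\alpha^*$.*

*Proof.* We use Thurston's spinning construction [Th1] in the proper CAT($-1$) space $\tilde Z$. Orient $\alpha$, triangulate $\operatorname{int}S\setminus\alpha$ ideally, and lift. Send each ideal vertex to the corresponding cusp point or attracting fixed point in $\partial\tilde Z$. The stabilizers of these points in $\pi_1(Z)$ are abelian, while those of the two ends of an edge do not commute. So each triangle determines three distinct points.

By Reshetnyak's majorization theorem [Re], a geodesic triangle in $\tilde Z$ is filled by a 1-Lipschitz map from its solid hyperbolic comparison triangle that is isometric on each side. By Arzelà–Ascoli the same holds for ideal triangles. Fill our triangles equivariantly, and glue the model triangles so that the maps agree.

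Points on two sides of a model triangle that lie on one horocycle about their common vertex map to one horosphere, because the map is 1-Lipschitz and isometric on the sides. So the holonomy around a vertex shifts horocycles by the amount by which the corresponding deck transformation shifts horospheres.

At a puncture this amount is zero, and the metric is complete there. At $\alpha$ it is the length of $\alpha^*$. The completion therefore adds a closed geodesic of this length on each side of $\alpha$. The spiralling edges converge to the axis, so the extended map sends both geodesics onto $\alpha^*$ with unit speed. Glue them accordingly. ∎

**Lemma 2.5.** *Let $f_n:\Sigma_n\to Z$ be $\pi_1$-injective 1-Lipschitz maps from hyperbolic surfaces of bounded area, whose images meet a fixed compact set. After passing to a subsequence, there are a compact connected surface $R$ with $\chi(R)<0$ and $\pi_1$-injective embeddings $\iota_n:R\to\Sigma_n$ such that the maps $f_n\iota_n$ are homotopic and have cuspidal boundary curves.*

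*Proof.* Choose $x_n\in\Sigma_n$ mapping into the compact set. The injectivity radius at $x_n$ is bounded below, so a subsequence of $(\Sigma_n,x_n)$ converges to a finite area hyperbolic surface. Let $R$ be its compact core and let $\iota_n$ be the approximating embeddings. By Arzelà–Ascoli a subsequence of $f_n\iota_n$ converges uniformly, so these maps are eventually homotopic. Their boundary curves have arbitrarily short representatives, and hence are cuspidal. ∎

### 2.3. The pared manifold

Let $N=\mathbb H^3/\Gamma$ have bounded genus, with $\Gamma$ infinitely generated. We may assume that the convex core has non-empty interior. Otherwise $\Gamma$ preserves a plane, and we bend slightly along a two-sided non-peripheral simple closed geodesic of the quotient surface. This does not change the homeomorphism type.

Let $N_0$ be the non-cuspidal part of $N$. A *product end* of $N_0$ is an end with a closed neighbourhood $F\times[0,\infty)$ meeting $\partial N_0$ in $\partial F\times[0,\infty)$, where $F$ is compact and connected. Such ends are isolated, so there are countably many. We can choose pairwise disjoint, locally finite neighbourhoods $F_i\times[-1,\infty)$ of them. Put

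$$X=N_0\setminus\bigcup_iF_i\times(0,\infty),\qquad P=X\cap\partial N_0 .$$

By (W1), applied to $N_0$, we have $\chi(F_i)<0$. So $(X,P)$ is pared, $\operatorname{int}X\cong N$, and $X$ has no product ends.

**Lemma 2.6.** *The manifold $X$ is exhausted by large blocks whose frontier components have uniformly bounded Euler characteristic.*

*Proof.* Let $K\subset X$ be compact and connected. Enlarge it to contain each $F_i\times[-1,0]$ that it meets. Enclose it in a compact set $L\subset N_0$ that meets each component of $\partial N_0$ in nothing, a single non-contractible annulus, or a whole torus.

Take a compact submanifold $M'\subset N$ with $L$ in its interior, whose boundary is transverse to $\partial N_0$ and has components of genus at most $g$. A curve of $\partial M'\cap\partial N_0$ that is contractible in $\partial N_0$ bounds a disk there that misses $L$. Surgery along innermost disks removes these curves without raising genus. The remaining curves are non-trivial in $N$, hence in $\partial M'$. So the frontier components of $Y=M'\cap N_0$ have $\chi\geq2-2g$.

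If $F_i\times[-1,0]$ misses $K$, push $Y$ off $F_i\times[0,\infty)$ using the product structure. The other surfaces $F_i\times\{0\}$ lie in $K$ and already miss $\operatorname{Fr}Y$. The component of $Y\cap X$ containing $K$ is the required block. ∎

**Lemma 2.7.** *No sequence of pairwise homotopic essential surfaces in $V$ leaves every compact set.*

*Proof.* We may assume that the surfaces $S_n$ are disjoint. By (W2), $S_1$ and $S_n$ cobound a product $R_n$. After passing to a subsequence, all $R_n$ lie on one side of $S_1$, and $S_{n+1}$ misses $R_n$. Then $R_n\subset R_{n+1}$ and the difference is a product. The union of the $R_n$ is closed because the $S_n$ are locally finite. So it is a product end of $X$, a contradiction. ∎

**Proposition 2.8.** *Let $S_n\subset X$ be surfaces of bounded Euler characteristic that leave every compact set and are essential outside a fixed large block $K$. Then:*

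1. *$S_n$ is essential in $X$ for all large $n$;*
2. *no loxodromic curve is homotopic to a simple curve on infinitely many $S_n$.*

*Proof.* Up to product pieces, $N\setminus K$ is obtained from $X\setminus K$ by attaching cusps along $\pi_1$-injective annuli and tori. This graph of spaces gives three facts.

- The components of $X\setminus K$ are $\pi_1$-injective in $N\setminus K$.
- A curve of $X\setminus K$ that is homotopic in $N\setminus K$ into a cusp is homotopic in $X\setminus K$ into $P$.
- Maps to $X\setminus K$ with non-abelian image on $\pi_1$ that are homotopic in $N\setminus K$ are homotopic in $X\setminus K$. This holds because the edge groups are abelian.

The manifold $N$ is its convex core with an open collar attached. So there is a compactly supported homeomorphism $\phi$ of $N$ taking $K$ into the interior of the core. Choose $\Delta\supset\phi(K)$ by Lemma 2.3.

For large $n$, the surface $S_n$ and the vertical annuli in the cusps over $\partial S_n$ miss both $\Delta$ and the support of $\phi$. The map $\phi^{-1}$ embeds $N\setminus\Delta$ in $N\setminus K$ and fixes $S_n$. Therefore $S_n$ is $\pi_1$-injective in $N\setminus\Delta$, its boundary curves are cuspidal, and its non-peripheral curves are not.

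Suppose (1) fails. Pass to a subsequence so that no $S_n$ is essential in $X$ and all lie in one component $Z$ of $N\setminus\Delta$. By the Loop Theorem and the proof of Lemma 2.1, there is a non-peripheral simple curve $\alpha_n\subset S_n$ that is trivial or parabolic in $N$. It has a closed geodesic representative in $Z$. This geodesic meets $\overline\Delta$, since otherwise it would be a closed geodesic of $N$.

Lemmas 2.4 and 2.5 now give subsurfaces $\iota_n(R)\subset S_n$ that are homotopic in $Z$ and have cuspidal boundary. Their boundary curves must be peripheral, so $\iota_n(R)$ is isotopic to all of $S_n$. Hence infinitely many $S_n$ are homotopic in $Z$, and so in $X\setminus K$. This contradicts Lemma 2.7.

For (2) we may assume that the $S_n$ are essential in $X$. Apply the previous paragraph with $Z=N$ and $K=\varnothing$, using the closed geodesic of the given curve as the compact set. ∎

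**Proposition 2.9.** *The pared manifold $(X,P)$ satisfies (a) and (b).*

*Proof.* By Lemma 2.6 we can construct the blocks $Y_m^j$ of §2.1, with $K_1$ containing any given compact set and with a bound on $\xi$ that does not depend on $K_1$.

Suppose that, for infinitely many $m$, some component $T_m^1$ of $\operatorname{Fr}Y_m^1$ is not essential. Its ancestors form a line of descent. By Lemmas 2.1 and 2.2 and Proposition 2.8(1), there are $j_0$ and $m$ such that $T_m^{j_0}$ is essential in $X$. An essential surface admits no compression, so $T_m^1=T_m^{j_0}$, a contradiction. This proves (a).

If (b) fails, Lemma 1.7 gives a subsurface $R$. By Proposition 2.8(2) it contains no simple loxodromic curve. Since it does contain a loxodromic curve, it is a pair of pants with parabolic boundary. Its copies in the surfaces $\operatorname{Fr}X_n$ are then isotopic to whole components, which contradicts Lemma 2.7. ∎

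## 3. Construction of the Hyperbolic Metric

In this section $(X,P)$ is a non-compact pared manifold satisfying (a) and (b), with an exhaustion $\{X_n\}$ as in (a) that satisfies (2). Note that $X_1$ contains loxodromic curves.

**Proposition 3.1.** *If $X$ has no free sides, then it is homeomorphic to a hyperbolic manifold with disjoint open cusp neighbourhoods removed.*

*Proof.* By Lemma 1.5 and Theorem 1.3 there are hyperbolic manifolds $N_n$ with non-cuspidal parts $N_n^0=X_n\setminus\operatorname{Fr}X_n$. Let $\rho_n$ be their holonomies.

Consider a frontier annulus of the window of $X_{m+1}$. If its core is parabolic, its boundary curves are peripheral and it is boundary parallel. If its core is loxodromic, it can be isotoped off $X_m$ by (2). Also by (2), $\pi_1(X_m)$ is not conjugate into the group of a component of the window. So it is conjugate into the group of a complementary component, and the $\rho_n$ are bounded on $\pi_1(X_m)$ up to conjugacy.

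Normalize a subsequence to converge on $\pi_1(X_1)$. The limit is non-elementary, so no further conjugation is needed. A diagonal subsequence converges to a representation $\rho$ of $\pi_1(X)$.

By Jørgensen's inequality, some neighbourhood of the identity meets the images of all the $\rho_n$ trivially. After passing to a subsequence, these images converge geometrically to a torsion-free discrete group $\Gamma\supset\rho(\pi_1X)$. Put $N=\mathbb H^3/\Gamma$. Uniform discreteness also gives:

$$\text{if }g=\lim\rho_n(g_n)\text{ and }g\rho(a)g^{-1}=\rho(b),\text{ then }g_nag_n^{-1}=b\text{ for large }n.\tag{3}$$

In particular $\rho$ is faithful. Suppose $g\in\Gamma$ commutes with $\rho(\pi_1P_i)$ for a component $P_i$ of $P$. Then $g_n\in\pi_1(P_i)$ by (3) and (iii), so $g\in\rho(\pi_1P_i)$. Thus the groups $\rho(\pi_1P_i)$ are maximal parabolic in $\Gamma$. By (3) they are pairwise non-conjugate.

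Let $N^0$ be $N$ minus the corresponding $\varepsilon$-cusps, for a small fixed $\varepsilon$. Let $f:(X,P)\to(N^0,\partial N^0)$ induce $\rho$.

**Claim 1:** *We can choose $f$ so that the sets $f(\operatorname{Fr}X_k)$ leave every compact set.*

*Proof of Claim:* Represent each frontier component $F$ by a pleated surface in $N$. If infinitely many of these meet a compact set, then Lemma 2.5 and (3) give a loxodromic curve of $X$ that is homotopic into infinitely many $F$. This contradicts (b).

Truncate each pleated surface along the horocycles of length $\varepsilon$. Through each remaining point there pass either a non-peripheral loop or two non-commuting loops, of uniformly bounded length. By (3) these cannot lie in the group of one of the removed cusps. So the truncated surfaces reach only a bounded depth in those cusps. Projecting vertically to $N^0$ moves points a bounded distance, and we use the resulting maps as $f|_F$. □

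Given a compact submanifold $U\subset N^0$, geometric convergence provides embeddings $\psi_n:(U,U\cap\partial N^0)\to(N_n^0,\partial N_n^0)$ for large $n$. Here we shrink, if necessary, the cusps of $N_n$ that do not correspond to components of $\partial N^0$ meeting $U$. If $f(X_k)\subset U$, then for large $n$ the map $\psi_nf|_{X_k}$ is homotopic to the inclusion as a map of pairs. We enlarge the domain of $\psi_n$ as needed.

Let $K\subset N^0$ be a compact connected submanifold containing $f(X_1)$. Choose $k\geq2$ such that $f(\operatorname{Fr}X_k)$ misses $K$. Choose a compact connected submanifold $U$ that is a neighbourhood of $K\cup f(X_k)$ and has only unbounded complementary components. For large $n$, Lemma 1.4 gives an embedding $e:X_k\to N_n^0$, isotopic to the inclusion, with

$$e(\operatorname{Fr}X_k)\subset\psi_n\big(U\setminus(K\cup\operatorname{Fr}U)\big).$$

**Claim 2:** *We have $\psi_n(K)\subset e(X_k)$, and $f|_{X_k}$ has odd degree over $K$.*

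*Proof of Claim:* The connected set $\psi_n(K)$ misses the frontier of $e(X_k)$ and carries the curves of $X_1$. By (2) it lies inside $e(X_k)$.

Take a homotopy of pairs from $\psi_nf|_{X_k}$ to $e$. For a component $F$ of $\operatorname{Fr}X_k$, lift the track $F\times I$ to the cover of $N_n^0$ corresponding to $\pi_1(F)$. Its two ends miss the preimage of $\psi_n(K)$, so its degree is constant over each component of that preimage.

Each such component is non-compact, because by (2) no finite index subgroup of $\pi_1(X_1)$ is conjugate into $\pi_1(F)$. The track is compact, so these degrees vanish. Therefore $\psi_nf|_{X_k}$ and $e$ have the same degree mod 2 over $\psi_n(K)$. □

**Claim 3:** *For large $n$ we have $e(X_k)\subset\psi_n(U)$, and $\psi_n^{-1}e$ is homotopic to $f|_{X_k}$.*

*Proof of Claim:* Choose $j>k$ such that $f(\operatorname{Fr}X_j)$ misses $U$. By Claim 2, with $U$ in place of $K$, the map $f|_{X_j}$ has odd degree over $U$. Its degree is zero far out in each of the finitely many components $O$ of $N^0\setminus U$. So each $O$ contains $f(F)$ for some component $F$ of $\operatorname{Fr}X_j$.

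Choose a compact connected set $O'\subset\overline O$ containing $f(F)$ and $\operatorname{Fr}O$. For large $n$, the set $\psi_n(O')$ misses $e(\operatorname{Fr}X_k)$. By (2) it contains a curve that is not homotopic into $X_k$, so it misses $e(X_k)$. Thus $e(X_k)$ misses $\psi_n(\operatorname{Fr}U)$, and the first assertion follows.

Now apply what we have proved to $(U,j)$ as well, with the same large $n$. We get a copy $X_j'$ of $X_j$, isotopic to it, that contains $\psi_n(U)$ and lies in the image of $\psi_n$. The maps $e$ and $\psi_nf|_{X_k}$ take values in $X_j'$ and are homotopic in $N_n^0$. By (2), $\pi_1(X_k)$ fixes only one vertex of the tree dual to $\operatorname{Fr}X_j'$. So they are homotopic in $X_j'$, and we pull the homotopy back by $\psi_n$. □

Letting $K$ grow, we obtain embeddings of pairs $e_i:X_{k_i}\to N^0$, homotopic to $f$, whose images form a nested exhaustion of $N^0$. By (3), the embedding $e_{i+1}^{-1}e_i$ is homotopic in $X$ to the inclusion. By (2) it is so in $X_{k_{i+1}}$. Using (W3) we change $e_{i+1}$ inductively, without changing its image or homotopy class, so that it extends $e_i$. The union is a homeomorphism $X\to N^0$. ∎

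To deal with free sides, which may be compressible, we enlarge $P$.

**Lemma 3.2.** *Let $\Sigma$ be a boundary component of the 3-dimensional convex core of a geometrically finite manifold. If $\Sigma$ is not a thrice-punctured sphere, it contains a simple closed curve that represents a primitive loxodromic element.*

*Proof.* Let $\mu$ be a minimal component of the bending lamination of $\Sigma$, or any simple closed geodesic if $\Sigma$ is not bent. It is compact, and its leaves are geodesics of the 3-manifold. If $\mu$ is a closed curve we are done.

Otherwise take a simple closed geodesic $c$ of $\Sigma$ that is very close to $\mu$ in the Hausdorff topology [CEG]. Long subarcs of $c$ are close to leaves of $\mu$. So $c$ is loxodromic, and it is homotopic to its geodesic representative by a homotopy with short tracks. This homotopy lies in a bicollar of $\Sigma$. If $c$ were a proper power in the manifold, it would therefore be one in $\Sigma$, which is impossible. ∎

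**Proposition 3.3.** *The interior of $X$ is hyperbolizable.*

*Proof.* By Proposition 3.1 we may assume that $X$ has free sides.

**Claim:** *There is $P'\supset P$ such that $(X,P')$ is pared, satisfies (a) and (b), and has only pairs of pants as free sides.*

*Proof of Claim:* We add annuli one at a time, going through the free sides in order. Suppose $P''$ has been obtained from $P$ by adding finitely many annuli, $(X,P'')$ is pared, and $\Sigma$ is a free side that is not a pair of pants. Choose $k$ so that $X_k$ contains $\Sigma$ and the added annuli.

The pair $(X_{k+1},P''\cap X_{k+1})$ is pared, and by (2) it is not an $I$-bundle as in Theorem 1.3(1). Lemma 3.2 gives a simple curve $c\subset\Sigma$ whose cyclic group is malnormal in $\pi_1(X_{k+1})$, and no power of which is homotopic in $X_{k+1}$ into $P''$. By Lemma 1.5, $c$ is loxodromic in $(X,P)$.

By (2), each non-trivial power of $c$, or of a previously added core, fixes only one vertex of the tree dual to $\operatorname{Fr}X_{k+1}$. So any conjugacy between such powers takes place in $\pi_1(X_{k+1})$. Hence adding a neighbourhood of $c$ to $P''$ preserves (iii). Each original free side needs finitely many steps, and the union $P'$ is a paring. It satisfies (b) because $P\subset P'$.

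For (a), tighten $X_{k+1}$ outside $X_k$ with respect to $P'$. Only annuli get compressed, so each new frontier component $G$ is homotopic to a $\pi_1$-injective subsurface of $\operatorname{Fr}X_{k+1}$. A non-peripheral curve of $G$ is loxodromic in $(X,P)$. By (2), a homotopy from it into $P'$ could be pushed off $X_k$, contrary to Lemma 2.1. So $G$ is essential in $(X,P')$. □

We now rename $P'$ as $P$, and choose the exhaustion to satisfy (2) again. Let $DX$ be the double of $X$ along its free sides. These are $\pi_1$-injective by the Loop Theorem, since they are pairs of pants with non-trivial boundary curves.

In the structure on $X_n$ given by Theorem 1.3, these pants are totally geodesic boundary components of the convex core. Doubling along them shows that $DX_n$ is pared. A failure of (iii) or (iv) in $DX$ would already occur in some $DX_n$, so $(DX,\partial DX)$ is pared.

The folding map $DX\to X$ takes $\partial DX$ to $P$, so the components of $\operatorname{Fr}DX_n$ are essential. If a fixed non-trivial curve is homotopic into $\operatorname{Fr}DX_n$ for all large $n$, then its folded image is parabolic. So it is peripheral in those surfaces, and is parabolic in $DX$. Thus $DX$ satisfies (a) and (b). By Proposition 3.1, it is the complement of cusps in a hyperbolic manifold $N$.

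Let $X^+\subset N$ be the union of $X$ with the vertical rays in the cusps over $P$. Then $\operatorname{int}X^+\cong\operatorname{int}X$, and $X^+$ is bounded by $\pi_1$-injective thrice-punctured spheres with vertical ends. Lift $X^+$ to the cover of $N$ corresponding to $\pi_1(X)$. Each complementary region is one side of such a sphere $\Sigma$ in $\mathbb H^3/\pi_1(\Sigma)\cong\Sigma\times\mathbb R$, so it is an open collar by [Wa]. Hence this cover is homeomorphic to $\operatorname{int}X$. ∎

We can now prove Theorem 1, which we recall.

**Theorem 3.4.** *An open 3-manifold of bounded genus with non-abelian fundamental group is hyperbolizable if and only if it is the interior of a pared manifold satisfying (a) and (b).*

*Proof.* Necessity is the Tameness Theorem if the group is finitely generated, and Proposition 2.9 otherwise. Sufficiency is Theorem 1.3 if $X$ is compact, and Proposition 3.3 otherwise. ∎

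## 4. Closed Incompressible Surfaces

Let $M=\operatorname{int}X$, with $X$ and $\{X_n\}$ as in Section 3. Fix a collar $\partial X\times[0,2)$ in which all the frontiers are vertical. The compact sets $K_n=X_n\setminus(\partial X\times[0,1/n))$ exhaust $M$.

**Lemma 4.1.** *Given $g$ and $j$, there is $n>j$ with the following property. Let $S\subset M\setminus K_n$ be a closed connected surface of genus between $1$ and $g$ that is $\pi_1$-injective in $M\setminus K_j$.*

1. *If $\partial X$ is $\pi_1$-injective, then $S$ is $\pi_1$-injective in $M$.*
2. *In general, either $S$ is isotopic in $M\setminus K_n$ to a level surface of the collar, or $\pi_1(M)$ contains a closed surface group of positive genus.*

*Proof.* Isotope $S$ in $M\setminus K_n$ to meet the annuli $\operatorname{Fr}X_n\setminus K_n$ minimally. By [Wa] we may assume that $S\cap X_n$ consists of level copies of components of $\partial X\cap X_n$.

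Cut $S$ along all the $\operatorname{Fr}X_m$ with $m\leq n$. By (iii) and minimality, each annular piece lifts to a strip joining two different lines of a single lift of $P$, up to a push along the collar. Consecutive annuli advance monotonically along that lift. By (1), a union of consecutive annuli therefore joins different lifts of the frontiers.

Let $S_m^-$ and $S_m^+$ be the unions of the non-annular components of $S\cap X_m$ and of $\overline{S\setminus X_m}$. The first sequence increases and the second decreases. If $n$ is large in terms of $g$ and $j$, Remark 1.6 gives $i$ with $j\leq i\leq n-2$ such that $S_i^-$ is isotopic to $S_{i+1}^-$, and $S_{i+1}^+$ is isotopic to $S_{i+2}^+$.

Now cut $S$ only along $G=\operatorname{Fr}X_{i+1}$, into inner and outer pieces. Every non-annular piece is homotopic into $X_i$ or into $\overline{X\setminus X_{i+2}}$. The outer pieces are $\pi_1$-injective in $\overline{X\setminus X_{i+1}}$, hence in $X$. In case (1) the inner pieces are $\pi_1$-injective too.

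In case (2), we are done if $S$ is a single inner piece. Otherwise compress each inner piece in $X_{i+1}$ until it is $\pi_1$-injective, and discard closed components. This creates no disks, since the boundary curves are non-trivial. An annulus created in this way joins different curves of $\partial G$, so by (iii) and (1) its lifts join different lifts of $G$. Reassemble the pieces and replace $S$ by a component of the result. This is a possibly singular closed surface of positive genus.

In both cases, no lifted piece has two boundary lines on one lift of $G$. We have seen this for annuli. For any other piece, the stabilizers of the two lines would generate a non-abelian subgroup of the group of a component of $G$. This would give a loxodromic curve on $G$ that is homotopic into $X_i$ or into $\overline{X\setminus X_{i+2}}$, contradicting (2).

So the map from the tree dual to the cutting curves of $S$ to the tree dual to $G$ is locally injective, and hence injective. An element of the kernel of $\pi_1(S)\to\pi_1(X)$ therefore lies in the group of a piece, and is trivial. ∎

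*Proof of Theorem 2.* The abelian case of (2) is clear. Otherwise write $M=\operatorname{int}X$ by Theorem 1. Both statements are standard if $X$ is compact, so assume it is not.

Take compact submanifolds $Y_m\subset M$ containing $K_m$ in their interiors, with boundary components of genus at most $g$. Tighten them in $M$ successively outside $K_m,K_{m-1},\dots,K_1$. Here we only compress along disks and discard spheres and compressible tori. The proof of Lemma 2.2 applies unchanged.

(1) We first check that $\partial X$ is $\pi_1$-injective. A side of a separating compressing disk contains either a handle of $\partial X$ or a neighbourhood of an end of $\partial X$. In the second case it contains a non-trivial curve of $P$. In both cases it is not simply connected. So any compressing disk would split $\pi_1(M)$ freely.

Suppose that, for infinitely many $m$, some component $T_m^1$ of $\partial Y_m^1$ is compressible in $M$. By Lemmas 2.2 and 4.1(1), one of these has an incompressible ancestor, which is impossible. So for large $m$ the component of $Y_m^1$ containing $K_1$ has incompressible boundary, with components of genus at most $g$. It is a compact core of a tame cover of $M$, and so is hyperbolizable. Since the exhaustion can start at any $K_j$, we get $M\in\mathcal M^B$.

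(2) Choose a ray $r\subset M$ that starts in $K_1$ and is proper in $X$. Some component of $\partial Y_m$ has odd intersection number with $r$. Compressions preserve the total parity. A discarded surface bounds a compact submanifold missing $K_1$, so it has even intersection number. Hence there is a line of descent consisting of surfaces with odd intersection number.

By Lemmas 2.2 and 4.1(2), one of these surfaces is homotopic in $X\setminus K_1$ into $\partial X$. But $r$ misses $\partial X$, a contradiction. So $X$ is compact. It is irreducible, has non-empty boundary and contains no closed incompressible surface, so it is a handlebody. ∎
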